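\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EU}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global strange attractors in Duffing's equation]{Global strange attractors\\ in the periodically forced Duffing equation}
\author{Claude}
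\date{Autonomous unpublished manuscript}
\subjclass[2020]{34C28; 34C15; 34C29; 37D45; 37C40}
\keywords{Duffing equation, Ueda attractor, strange attractors, rank-one dynamics, SRB measures}

\begin{abstract}
We prove that Duffing's equation $\ddot x+k\dot x+\alpha x+x^3=B\sin t$ has strange attractors for every value of $\alpha$, including Ueda's case $\alpha=0$. For each sufficiently large $k$ there is a set of amplitudes $B$ of positive Lebesgue measure for which almost every initial condition in the plane has a positive Lyapunov exponent and is distributed according to a single mixing Sinai--Ruelle--Bowen (SRB) measure. The amplitudes are of order $k^4e^{6\pi k}$. In this regime we show that the half-period map has a singular limit, the circle map $\theta\mapsto a+K\cos\theta$, and that the limit governs all solutions. Within the same regime, we locate the threshold at which convergence of all solutions to one periodic solution is lost.
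\end{abstract}

\maketitle

\section{Introduction}

The equation
\begin{equation}\label{duffing}
\ddot x+k\dot x+\alpha x+x^3=B\sin t,\qquad k>0,\quad B>0,\quad \alpha\in\RR,
\end{equation}
goes back to Duffing \cite{Du} and is a basic model of a forced nonlinear oscillator. It describes a hardening spring when $\alpha>0$, a buckled beam when $\alpha<0$, and a circuit with a saturable inductor when $\alpha=0$. It is also a textbook example of chaos, although the chaos seen in simulations is much stronger than what has been proved. In this article we show that there are parameters for which \emph{almost every} solution of \eqref{duffing} is chaotic.

\subsection{Strange attractors in Duffing's equation}
Ueda \cite{Ue} observed that, for $\alpha=0$, the period map of \eqref{duffing} seems to have a strange attractor. Ruelle \cite{Ru} made it widely known as the \emph{Japanese attractor}. Holmes \cite{Ho} reported a similar object for $\alpha<0$. Simulations cannot distinguish such an attractor from a sink of very long period, and a horseshoe does not decide the matter, because it attracts a set of measure zero. The problem of proving that these attractors exist is discussed in \cite{GH}.

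The analytic results rely on a separatrix of the unforced equation. For $\alpha<0$ and small $k,B$, Melnikov's method gives horseshoes and homoclinic tangencies \cite{Ho,GH}. The theorem of Mora and Viana \cite{MV} produces strange attractors near generic tangencies. These attractors are small, and the theorem says nothing about the rest of the phase space. The same route has recently been followed for the R\"ossler system \cite{Ca}. The results of \cite{WO,WOk} concern perturbations of a dissipative homoclinic loop. They apply to variants of \eqref{duffing} with nonlinear damping, but linear damping excludes such a loop. For $\alpha\ge0$ there is no saddle at all.

To our knowledge, no strange attractor had been established for \eqref{duffing} with $\alpha\geq0$, and there was no $\alpha$ for which almost every solution was known to be chaotic at some $(k,B)$. We settle both existence questions, for every $\alpha$.

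\subsection{Rank-one attractors and singular limits}
Building on \cite{BC,BY}, Wang and Young \cite{WY01,WY02,WY08,WY13} proved that families of surface maps close to a suitable family of circle maps have SRB measures for a set of parameters of positive measure.

We take our strategy from Rodrigues' application of this theory to a heteroclinic attractor \cite{Ro}, which in turn builds on Wang and Ott \cite{WO}. A long passage near a focus contracts strongly and rotates by a large angle that depends on the initial condition. After a rescaling, the divergent part of this angle is reduced modulo $2\pi$ and used as a new parameter. The return map then converges to a circle map, whose expansion is measured by a \emph{twisting number}.

In \eqref{duffing} there is no heteroclinic network. When $B$ is large, however, the bottom of the potential well is a slowly moving focus, which degenerates each time the force changes sign. We let these moments play the role of the heteroclinic connections.

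Large amplitudes have been studied before by non-rigorous methods. Parlitz and Lauterborn \cite{PL} found numerically a recurring pattern of bifurcations, and Byatt-Smith \cite{BS} gave an asymptotic analysis. Eilenberger and Schmidt \cite{ES} used an adiabatic approximation to derive Poincar\'e maps and reduce them to circle maps, so the picture behind Theorem~\ref{thA} is anticipated in their work. Our contribution is the proof. We identify a regime in which the convergence holds with all derivatives, control all initial conditions, and show that the twisting number does not vanish.

\subsection{Structure of the article}
Sections \ref{s:prel} and \ref{s:setting} fix the terminology and the parameter regime, and Section \ref{s:results} states the results. Section \ref{s:rank} contains the theorem of Wang and Young in the form we need. The analysis of the differential equation is in Section \ref{s:local}. The three theorems are proved in Sections \ref{s:A}, \ref{s:B} and \ref{s:C}. Section \ref{s:mech} describes the geometry and the questions left open.

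\section{Preliminaries}\label{s:prel}

\subsection{The period map}
Let $\cP$ be the map of the $(x,\dot x)$-plane that takes the state at $t=0$ to the state at $t=2\pi$. If $x(t)$ solves \eqref{duffing}, so does $-x(t+\pi)$. Hence $\cP=\cG^2$, where
$$
\cG\big(x(0),\dot x(0)\big)=-\big(x(\pi),\dot x(\pi)\big)
$$
is the \emph{half-period map}. It is an analytic diffeomorphism of $\RR^2$ with
\begin{equation}\label{det}
\det D\cG\equiv e^{-\pi k}.
\end{equation}
The \emph{global attractor} is the compact invariant set that attracts all bounded sets. The equation is \emph{convergent} if this set is an asymptotically stable fixed point of $\cP$.

\subsection{Strange attractors and SRB measures}
We call the global attractor \emph{strange} if
$$
\lim_{n\to\infty}\frac1n\log\|D\cP^n(Z)\|>0\qquad\text{for Lebesgue almost every } Z\in\RR^2 .
$$
An invariant probability measure $\nu$ is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. A point is \emph{generic} for $\nu$ if the empirical measures of its forward orbit converge weakly to $\nu$.

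\section{Setting}\label{s:setting}

\subsection{Constants}
Given $(k,B)$, put
$$
\eps=B^{-1/4},\qquad \gamma=k\eps,\qquad b=e^{-\pi k/2},\qquad
\chi=b\,\gamma^{-1/3}=B^{1/12}k^{-1/3}e^{-\pi k/2}.
$$
We parametrise the amplitudes near $B$ by
$$
B_a=\Big(B^{1/3}-\frac a{d_*}\Big)^3=\sigma^3B,\qquad
\sigma=1-\frac{\eps^{4/3}a}{d_*},\qquad d_*=\sqrt3\int_0^\pi(\sin t)^{1/3}dt .
$$
The interval $W(B)=\{B_a:|a|\le2\pi\}$ is the \emph{window} around $B$.

\subsection{The parameter regime}
We assume that:
\begin{enumerate}
\item[\textbf{(P1)}] $\alpha\in\RR$ is fixed and $k$ is large;
\item[\textbf{(P2)}] $\chi$ belongs to a fixed compact subset of $(0,\infty)$;
\item[\textbf{(P3)}] $a$ belongs to a fixed bounded set.
\end{enumerate}
The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $k\to\infty$. They, and the constants denoted by $C$, are uniform under \textbf{(P2)}--\textbf{(P3)}. Since $b=\chi(k\eps)^{1/3}$, we have $k\asymp\log(1/\eps)$ and
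\begin{equation}\label{sizes}
\eps^{1/3}=o(b),\qquad b^{3/2}=o(\eps^{1/3}),\qquad \eps\le\gamma\le\eps^{23/24}.
\end{equation}

\subsection{The rescaled equation}
In \eqref{duffing} with amplitude $B_a$, set $t=\eps\tau$, $x=\sigma X/\eps$ and $\dot x=\sigma^2V/\eps^2$. With $'=d/d\tau$ we obtain
\begin{equation}\label{sys}
X'=\sigma V,\qquad V'=\sigma(F-X^3)-\gamma V-\frac{\alpha\eps^2}{\sigma}X,\qquad F(\tau)=\frac{\sin\eps\tau}{\eps}.
\end{equation}
Half a period is the interval $[0,\ell]$, where $\ell=\pi/\eps$. We write $Z=(X,V)$ and $\cG_a(Z(0))=-Z(\ell)$. On $[0,\ell]$,
\begin{equation}\label{F}
\begin{gathered}
F\asymp\min(\tau,\ell-\tau),\qquad |F'|\le1,\qquad F''=-\eps^2F,\\
\eps\le C(1+F)^{-1},\qquad \gamma\le C(1+F)^{-23/24}.
\end{gathered}
\end{equation}
On bounded intervals of $\tau$, system \eqref{sys} converges to the \emph{limit equation}
\begin{equation}\label{lim}
X'=V,\qquad V'=\tau-X^3 .
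\end{equation}
We regard \eqref{lim} on $[0,\infty)$ as the case $\eps=\gamma=0$, $\sigma=1$, $F=\tau$, $\ell=\infty$ of \eqref{sys}. The bounds \eqref{F} remain true in this case.

\begin{remark}
Although $k$ is large, the oscillator is lightly damped. Its natural frequency is typically of order $B^{1/3}$, whereas $k\sim(\log B)/6\pi$.
\end{remark}

\section{Presentation of the results}\label{s:results}

Our first result gives the asymptotic form of the half-period map. It involves an absolute constant $c_*>0$, defined in \eqref{cstar} in terms of the limit equation alone. The \emph{twisting number} of \eqref{duffing} is
$$
K=K(k,B)=c_*\,\chi=c_*\,B^{1/12}k^{-1/3}e^{-\pi k/2}.
$$

\begin{maintheorem}\label{thA}
Assume \textbf{\upshape(P1)}--\textbf{\upshape(P2)}. There are a number $\Theta\in\RR$ and a real-affine coordinate $z\in\CC$ on the $(X,V)$-plane, depending on $(k,B)$ but not on $a$, with the following properties.
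\begin{enumerate}
\item For all $R>0$ and $r\geq0$,
$$
\cG_a(z)=\exp\big(i(\Theta+a+K\re z)\big)+o(1)
$$
in the $C^r$ norm with respect to $(z,a)$ on $\{|z|\le R,\ |a|\le2\pi\}$.
\item For large $k$ and $|a|\le 2\pi$, the map $\cG_a$ sends the annulus $\cM=\{\frac12\le|z|\le\frac32\}$ into its interior, and every bounded subset of the plane is sent into $\cM$ by some iterate of $\cG_a$.
\end{enumerate}
\end{maintheorem}

All solutions are therefore governed by the circle maps $\theta\mapsto\Theta+a+K\cos\theta$. The next statement is the main result of the article.

\begin{maintheorem}\label{thB}
Fix $\alpha\in\RR$ and an integer $n\ge100$. There exist $k_0,\delta>0$ such that, if $k\ge k_0$ and $|K(k,B)-2\pi n|\le\delta$, then the window $W(B)$ contains a set of amplitudes of positive Lebesgue measure for which:
\begin{enumerate}
\item the global attractor of \eqref{duffing} is strange;
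\item $\cP$ has a unique ergodic SRB measure $\nu$, and Lebesgue almost every point of $\RR^2$ is generic for $\nu$;
\item $(\cP,\nu)$ is mixing, with exponential decay of correlations for H\"older observables.
\end{enumerate}
\end{maintheorem}

The equation $K(k,B)=2\pi n$ can be solved for $B$ whatever $k$ is. So \emph{every} sufficiently large damping admits a positive measure set of such amplitudes. By Fubini's theorem, the corresponding pairs $(k,B)$ do not form a null set. For these parameters, \eqref{duffing} has no asymptotically stable periodic solution of any period.

The last result shows that chaotic and regular amplitudes alternate, and that $K=1$ is the threshold for convergence within our regime.

\begin{maintheorem}\label{thC}
Fix $\alpha\in\RR$ and a compact set $\mathcal K\subset(0,\infty)\setminus\{1\}$. Let $k$ be sufficiently large and $K(k,B)\in\mathcal K$.
\begin{enumerate}
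\item If $K<1$, then \eqref{duffing} is convergent for every amplitude in $W(B)$.
\item If $K>1$, then $W(B)$ contains an interval of amplitudes with an unstable $2\pi$-periodic solution, and an interval with an asymptotically stable one.
\end{enumerate}
\end{maintheorem}

For comparison, classical criteria for convergence such as Loud's \cite{Lo}, which are designed for general bounded forcing, require a damping of order at least $B^{1/3}$.

\section{Theory of rank-one maps}\label{s:rank}

Let $\EU^1=\RR/2\pi\mathbb Z$. For $h\in C^2(\EU^1,\EU^1)$, let $\mathcal C$ be its critical set and $\mathcal C_\delta$ the open $\delta$-neighbourhood of $\mathcal C$.

\subsection{Misiurewicz-type maps}
The map $h$ is of \emph{Misiurewicz type} if there are $\delta_0,\lambda_0>0$, $c_0\in(0,1]$ and $m_0\geq1$ such that:
\begin{enumerate}
\item[(M1)] if $\theta,\dots,h^{m-1}(\theta)\notin\mathcal C_{\delta_0}$, then $|(h^m)'(\theta)|\ge e^{\lambda_0m}$ when $m\ge m_0$, and $|(h^m)'(\theta)|\ge c_0e^{\lambda_0m}$ when $h^m(\theta)\in\mathcal C_{\delta_0}$;
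\item[(M2)] $h''\ne0$ on $\mathcal C_{\delta_0}$, and $h^m(\mathcal C)\cap\mathcal C_{\delta_0}=\emptyset$ for all $m\ge1$;
\item[(M3)] for each $\theta\in\mathcal C_{\delta_0}\setminus\mathcal C$ there is $p\ge1$ with $h^j(\theta)\notin\mathcal C_{\delta_0}$ for $0<j<p$ and $|(h^p)'(\theta)|\ge c_0^{-1}e^{\lambda_0p/3}$.
\end{enumerate}

\subsection{Rank-one maps}
Identify $\cM$ with $\EU^1\times[-\frac12,\frac12]$, with coordinates $(\theta,y)$. Consider maps $\cF_{a,m}:\cM\to\operatorname{int}\cM$, where $m\in\mathbb N$ and $a$ ranges over a compact interval with $a^\star$ in its interior. The hypotheses are as follows.
\begin{description}
\item[(H1) Regularity] Each $\cF_{a,m}$ is an embedding and is $C^3$ in $(\theta,y,a)$. The ratio of the values of $|\det D\cF_{a,m}|$ at any two points is bounded independently of $a$ and $m$.
\item[(H2)--(H3) Singular limit] As $m\to\infty$, the maps $\cF_{a,m}$ converge to a map $(f_a(\theta,y),0)$, in the $C^3$ norm with respect to $(\theta,y,a)$. We write $h_a=f_a(\cdot,0)$.
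\item[(H4) Expansion] The map $h_{a^\star}$ is of Misiurewicz type.
\item[(H5) Transversality] For each critical point $c$ of $h_{a^\star}$, let $c(a)$ be its continuation. Let $q(a)$ be the continuation of $h_{a^\star}(c)$ as a point with constant itinerary. Then $\frac d{da}\big(h_a(c(a))-q(a)\big)\neq0$ at $a^\star$.
\item[(H6) Nondegeneracy at turns] $\partial_yf_{a^\star}(c,0)\ne0$ at each critical point $c$.
\item[(H7) Mixing] $\lambda_0>\log10$, and $h_{a^\star}$ maps each maximal interval of monotonicity onto $\EU^1$.
\end{description}

\subsection{The theorem of Wang and Young}
The following result is due to Wang and Young \cite{WY01,WY02,WY08,WY13}. Formulations of this kind are collected in \cite{OS} and \cite{WO}; our (H7) is stronger than the mixing conditions used there.

\begin{theorem}\label{WY}
Assume {\upshape(H1)--(H7)}. For every sufficiently large $m$ there is a set of values of $a$, of positive Lebesgue measure, for which $\cF_{a,m}$ has a unique ergodic SRB measure $\nu$. This measure is mixing and has exponential decay of correlations for H\"older observables. Lebesgue almost every point of $\cM$ has a positive Lyapunov exponent and is generic for $\nu$.
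\end{theorem}

\section{Local and transition maps}\label{s:local}

We study \eqref{sys} first where $F$ is large, and then near the zeros of $F$. The tools are the classical ones of averaging theory \cite{AKN}, but the remainders must be uniform over the whole half-period.

\subsection{Local coordinates}\label{ss:coord}
For a frozen value $F\ge0$, the Hamiltonian $\frac12V^2+\frac14X^4-FX$ is strictly convex. Its orbits are the equilibrium $(F^{1/3},0)$ and closed curves around it. The \emph{action} $\cJ(X,V,F)$ is the area enclosed by the orbit of $(X,V)$, divided by $2\pi$. If $X,V,F$ have weights $1,2,3$, then $\cJ$ is homogeneous of degree $3$ and the period is homogeneous of degree $-1$.

For $F>0$, put $X=F^{1/3}Y$ and $V=F^{2/3}P$, so that $\cJ(X,V,F)=F\cJ(Y,P,1)$. Let $\bn_0=(P,1-Y^3)$. In one degree of freedom the Birkhoff normal form converges \cite{SM}. So near $(1,0)$ there is a real-analytic coordinate $\zeta\in\CC$, with constant Jacobian, in which
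$$
\cJ(Y,P,1)=\zeta\bar\zeta,\qquad \bn_0=-i\,\Omega(\zeta\bar\zeta)\,\zeta .
$$
Since the Hamiltonian is even in $P$, we may choose $\zeta$ so that $P\mapsto-P$ becomes complex conjugation.

The displacement $\eta=Y-1$ solves $\ddot \eta+3\eta+3\eta^2+\eta^3=0$. To second order in its amplitude $\rho$, an oscillation has action $\sqrt3\rho^2/2$ and, by \cite[\S28]{LL}, frequency $\sqrt3+\big(\frac3{8\sqrt3}-\frac{5\cdot9}{12\cdot3\sqrt3}\big)\rho^2$. Therefore
\begin{equation}\label{Omega}
\Omega(I)=\sqrt3-\tfrac7{12}I+O(I^2).
\end{equation}

\subsection{An absorbing set}

\begin{lemma}\label{l:abs}
Along every real solution of \eqref{sys}, including the case \eqref{lim},
$$
\cJ(\tau)\le C\big(e^{-\gamma\tau/2}\cJ(0)+1\big),\qquad 0\le\tau\le\ell .
$$
Consequently there is a compact set of the $(X,V)$-plane, independent of the parameters, into which every bounded set is sent by some iterate of $\cG_a$.
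\end{lemma}

\begin{proof}
Let $\varphi_s$ be the frozen flow, $\mathcal L$ the derivative along it, and $\Pi$ its period. The functions $\cJ$ and $\Pi$ are smooth away from $(X,V,F)=0$; at the equilibria this follows from \S\ref{ss:coord}. If $g$ has zero mean on each orbit, then $U=\Pi^{-1}\int_0^\Pi s\,g\circ\varphi_s\,ds$ solves $\mathcal LU=g$. The orbit mean of $\partial_F\cJ$ is $0$, and that of $V\partial_V\cJ$ is $\frac1{2\pi}\oint V\,dX=\cJ$. So there are functions $W_1,W_2$, smooth away from the origin and homogeneous of degrees $-1$ and $2$, with
$$
\mathcal LW_1=-\partial_F\cJ,\qquad \mathcal LW_2=V\partial_V\cJ-\cJ .
$$
Let $\tilde\cJ$ be $\cJ+(F'W_1+\gamma W_2)/\sigma$, multiplied by a fixed smooth cut-off in $(X,V,F)$ that vanishes near the origin and equals $1$ outside a bounded set. Put $\varrho=(1+F+\cJ)^{1/3}$. Away from the origin, a continuous homogeneous function of degree $d$ is $O(\varrho^d)$. Thus $\tilde\cJ-\cJ=O(\varrho^{-1}+\gamma\varrho^2)$.

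In the derivative of $\tilde\cJ$ along \eqref{sys}, the first-order terms add up to $-\gamma\cJ$, by the choice of $W_1$ and $W_2$. The other terms are $O(\varrho^{-4})$, $O(\gamma\varrho^{-1})$, $O(\gamma^2\varrho^2)$ or $O(\eps^2\varrho^2)$. As $\eps\le\gamma$ and $\gamma\varrho^{-1}\le\varrho^{-4}+\gamma^2\varrho^2$, we get
$$
\tilde\cJ'=-\gamma\tilde\cJ+O(\varrho^{-4}+\gamma^2\varrho^2).
$$
Now $\varrho^2\le(1+F)^{2/3}+\cJ$. By \eqref{F}, it follows that $|\tilde\cJ-\cJ|\le C+C\gamma\cJ$ and
$$
\tilde\cJ'\le-(\gamma-C\gamma^2)\tilde\cJ+C(1+F)^{-5/4}.
$$
The last term has a bounded integral over $[0,\ell]$, which proves the inequality. Finally, $F$ vanishes at $0$ and $\ell$, and $\cJ(\cdot,0)$ is even and proper. Hence $\cJ(\cG_aZ,0)\le Cb\,\cJ(Z,0)+C$, with $Cb<\frac12$ for large $k$.
\end{proof}

\subsection{The passage near the moving focus}
We work on $[T,\ell-T]$, where $T$ is a large constant. We shall also need complex initial conditions and complex $a$. In that case a variable such as $\xi$ and its conjugate $\bar\xi$ are treated as independent, each equation is accompanied by the holomorphic extension of its conjugate, and $\|\xi\|=\max(|\xi|,|\bar\xi|)$. Put
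$$
A(\tau)=F^{-1/2}e^{-\gamma\tau/2}.
$$

\begin{lemma}\label{l:nf}
There is an analytic change of coordinates $\zeta=\xi+O(F^{-31/24})$, depending on $\tau$ but not on $a$, that transforms \eqref{sys} into
\begin{equation}\label{nf}
\xi'=-i\sigma F^{1/3}\Omega(\xi\bar\xi)\,\xi+\frac{A'}A\,\xi+R_0+(\sigma-1)R_1 .
\end{equation}
The remainders are holomorphic on a fixed neighbourhood of $(\xi,\bar\xi)=0$, where $R_0=O(F^{-9/4})$ and $R_1=O(F^{-23/24})$. The term $R_0$ does not depend on $a$.
\end{lemma}

\begin{proof}
In the variables $(Y,P)$ the vector field is
$$
F^{1/3}\big(\sigma\bn_0+\mu\bn_1+\kappa\bn_2\big)-\alpha\eps^2\sigma^{-1}F^{-1/3}(0,Y),
$$
where $\bn_1=(-Y,-2P)$, $\bn_2=(0,-P)$, $\mu=\frac13F'F^{-4/3}$ and $\kappa=\gamma F^{-1/3}$. By \eqref{F},
\begin{equation}\label{mukappa}
|\mu|+\kappa\le CF^{-31/24},\qquad
F^{1/3}(\mu^2+\kappa^2)+|\mu'|+|\kappa'|+\eps^2F^{-1/3}\le CF^{-9/4}.
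\end{equation}
Let $\langle\bn_j\rangle$ be the average of $\bn_j$ over the rotations of $\zeta$. The fields $\bn_1,\bn_2$ commute with $P\mapsto-P$, so their averages are radial. They have constant divergences $-3$ and $-1$. Hence $\langle\bn_1\rangle=-\frac32\zeta$ and $\langle\bn_2\rangle=-\frac12\zeta$.

There are analytic fields $U_j$ with $[\bn_0,U_j]=\bn_j-\langle\bn_j\rangle$. Indeed, write $\bn_0=\Omega\mathbf r$, where $\mathbf r$ generates the rotations. Then $[\bn_0,U]=\Omega[\mathbf r,U]-(U\Omega)\mathbf r$. Integration along the rotations gives a field $\tilde U$ of zero average with $\Omega[\mathbf r,\tilde U]=\bn_j-\langle\bn_j\rangle$. The function $\tilde U\Omega$ has zero average, so a second integration gives a function $g$ with $\Omega\,\mathbf rg=\tilde U\Omega$. Take $U_j=\tilde U+g\mathbf r$.

Substitute $\zeta=\xi+\mu U_1(\xi)+\kappa U_2(\xi)$. For $\sigma=1$ this replaces $\bn_1,\bn_2$ by their averages, with an error bounded by the second expression in \eqref{mukappa}. The averages contribute $-\frac12F^{1/3}(3\mu+\kappa)\xi=(A'/A)\xi$. For general $\sigma$, the additional term is $(\sigma-1)F^{1/3}\big(\bn_0(\xi)+O(F^{-31/24})\big)$.
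\end{proof}

We compare all solutions with one that hardly oscillates. Let $Z_*=(X_*,V_*)$ be the solution of \eqref{sys} with $a=0$ whose coordinate $\xi_*$ vanishes at $\tau=1/\gamma$.

\begin{lemma}\label{l:diff}
On $[T,\ell-T]$ we have $|\xi_*|\le CF^{-5/4}$. Write any other solution as $\xi=\xi_*+Av$. Given $N$, if $T$ is large enough, then in the region $\|Av\|\le NF^{-1/2}$,
\begin{equation}\label{v}
v'=-i\sigma F^{1/3}\Omega(A^2v\bar v)\,v+Q_0+Q_1 .
\end{equation}
Here $Q_0$ and $Q_1$ are holomorphic, $Q_0$ is independent of $a$, $Q_1=0$ when $a=0$, and
\begin{equation}\label{Q}
\|Q_0\|\le CF^{-17/12}\|v\|,\qquad \int_T^{\ell-T}\sup_v\|Q_1\|\,d\tau=o(b).
\end{equation}
The constant $C$ depends on $N$ but not on $T$.
\end{lemma}

\begin{proof}
The first term of \eqref{nf} does not change the modulus of a real solution. Hence
$$
|\xi_*(\tau)|\le CF(\tau)^{-1/2}\Big|\int_{1/\gamma}^\tau F(s)^{-7/4}e^{\gamma(s-\tau)/2}ds\Big| .
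$$
For $\tau\le1/\gamma$ the integral is $O(\tau^{-3/4})$. For $\tau\ge1/\gamma$, the range $s\le\tau/2$ contributes $O(\gamma^{3/4}e^{-\gamma\tau/4})=O(\tau^{-3/4})$, and the range $s\ge\tau/2$ contributes $O(F(\tau)^{-3/4})$. This proves the first assertion, and shows that $\xi_*$ stays in the domain of the coordinates.

Let $g(\xi)=\Omega(\xi\bar\xi)\xi$ and $u=Av$. Since $g$ has no quadratic terms,
$$
\|g(\xi_*+u)-g(\xi_*)-g(u)\|\le C|\xi_*|\,\|u\|\,(|\xi_*|+\|u\|)\le CF^{-7/4}\|u\| .
$$
After multiplication by $F^{1/3}/A$, this is $O(F^{-17/12}\|v\|)$. By Cauchy's estimate, the increment of $R_0$ contributes $O(F^{-9/4}\|v\|)$. These two terms form $Q_0$. The rest is
$$
Q_1=\frac{\sigma-1}{A}\Big(R_1-iF^{1/3}\big(g(\xi_*+u)-g(u)\big)\Big)=O\big(\eps^{4/3}F^{-5/12}b^{-1}\big).
$$
Its integral is $O(\eps^{3/4}/b)$, which is $o(b)$ by \eqref{sizes}.
\end{proof}

\subsection{The transition through a zero of the force}

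\begin{lemma}\label{l:plus}
Equation \eqref{lim} has exactly one solution $Z_+=(X_+,V_+)$ with
\begin{equation}\label{quiet}
(Y-1,P)=O(\tau^{-5/4})\qquad\text{as }\tau\to+\infty .
\end{equation}
If $v$ is defined relative to $Z_+$, then for every other real solution $|v|^2$ tends to a finite positive limit. As $k\to\infty$, we have $Z_*\to Z_+$ on bounded intervals, and
$$
Z_c:=-Z_*(\ell)\longrightarrow Z_-:=\big(-X_+(0),V_+(0)\big).
$$
\end{lemma}

\begin{proof}
By Lemmas \ref{l:nf} and \ref{l:diff}, the solutions $Z_*$ are precompact on bounded intervals, and all their limits satisfy \eqref{quiet}. Choose one limit $Z_+$ and use it in place of $Z_*$ for equation \eqref{lim}. The proof of \eqref{v} applies, with $Q_1=0$. By Lemma \ref{l:abs}, every real solution has $\xi=O(\tau^{-1/2})$, and so $\big||v|'\big|\le C\tau^{-17/12}|v|$ for large $\tau$. Unless $v\equiv0$, the function $\log|v|$ has a finite limit. This also gives uniqueness, and hence $Z_*\to Z_+$.

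The function $s\mapsto(X_*,-V_*)(\ell-s)$ solves \eqref{sys} with $a=0$ and $\gamma$ replaced by $-\gamma$. Its limits also solve \eqref{lim} and satisfy \eqref{quiet}. It therefore converges to $Z_+$, and we evaluate at $s=0$.
\end{proof}

A solution that reaches the end of a half-period without oscillating thus starts the next one near $Z_-$. The whole construction depends on the fact that it then oscillates.

\begin{lemma}\label{l:pos}
We have $X_+>0$ on $[0,\infty)$. In particular, $Z_-\ne Z_+(0)$.
\end{lemma}

\begin{proof}
Let $c=2^{-1/4}$, and define an increasing function $U\ge c$ on $[0,\infty)$ by
$$
\tau=U^3-c^{12}U^{-9}.
$$
We estimate its residual $r=U''+U^3-\tau$. The convex function $d\tau/dU=3U^2+9c^{12}U^{-10}$ equals $12c^2$ at $U=c$. Its minimum, attained at $U^{12}=15c^{12}$, is $\frac{18}5\,15^{1/6}c^2>5c^2$. So $U'$ increases from $1/(12c^2)$ to a value below $1/(5c^2)$ and then decreases to $0$. Using $c^4=\frac12$, we find
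$$
\int_0^\infty|U''|\,d\tau\le\Big(\frac25-\frac1{12}\Big)\frac1{c^2}=\frac{19}{30}c^2
$$
and
$$
\int_0^\infty(U^3-\tau)\,d\tau=\int_c^\infty\frac{c^{12}}{U^9}\Big(3U^2+\frac{9c^{12}}{U^{10}}\Big)dU=c^6=\frac12c^2 .
$$
Thus $\int_0^\infty|r|\le\frac{17}{15}c^2$.

The difference $u=X_+-U$ solves $u''+3U^2u+3Uu^2+u^3=-r$. Its energy
$$
E=\tfrac12u'^2+u^2\big(\tfrac32U^2+Uu+\tfrac14u^2\big)\ \ge\ \tfrac12u'^2
$$
satisfies
$$
E'=-ru'+U'u^2(3U+u).
$$
By \eqref{quiet}, $u=O(\tau^{-11/12})$ and $u'=O(\tau^{-7/12})$, so $E\to0$ at infinity.

Suppose that $X_+$ has a zero in $[0,\infty)$, and let $\tau_0$ be the last one. On $[\tau_0,\infty)$ we have $3U+u>0$, hence $E'\ge-|r|\sqrt{2E}$. Integration gives $2E(\tau_0)\le(\frac{17}{15})^2c^4$. But $u(\tau_0)=-U(\tau_0)$, so $2E(\tau_0)\ge\frac32U(\tau_0)^4\ge\frac32c^4$. This is impossible, since $(\frac{17}{15})^2<\frac32$.
\end{proof}

We denote by $J_\infty$ the limit of $|v|^2$ along the solution of \eqref{lim} that starts at $Z_-$. By the last two lemmas, $J_\infty>0$.

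\section{Proof of Theorem \ref{thA}}\label{s:A}

We follow the solution of \eqref{sys} with
$$
Z(0)=Z_c+b\,\bu ,
$$
where $(\bu,a)$ lies in an arbitrary bounded subset of $\CC^2\times\CC$. Uniform convergence on such sets will give convergence of all derivatives. Put $\tau_1=3\ell/4$, and note that $F\asymp\tau$ on $[T,\tau_1]$.

\subsection{The twist}
Write $v=\sqrt J\,e^{-i\phi}$ and $\bar v=\sqrt J\,e^{i\phi}$. Consider the convex domain
$$
\mathcal D=\{|J-J_\infty|\le J_\infty/2,\ |\im\phi|\le N_0\},
$$
where $N_0$ will be chosen below. We fix $T$ so large that Lemma \ref{l:diff} applies on a slightly larger domain. Equation \eqref{v} becomes
\begin{equation}\label{polar}
J'=q_1+e_1,\qquad \phi'=\sigma F^{1/3}\Omega(A^2J)+q_2+e_2 .
\end{equation}
The terms $q_i$ do not depend on $a$. By \eqref{Q} and Cauchy's estimate, they and their first derivatives in $(J,\phi)$ are $O(\tau^{-17/12})$ on $\mathcal D$. The terms $e_i$ vanish when $a=0$, and $\int|e_i|=o(b)$.

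Let $(J_0,\phi_0)$ be the real solution given by $\bu=0$, $a=0$. On bounded intervals it converges to the solution of \eqref{lim} starting at $Z_-$, and $J_0'=O(\tau^{-17/12})$. So, for large $T$ and $k$, we have $|J_0-J_\infty|\le J_\infty/4$ on $[T,\tau_1]$, and $J_0(\tau_1)\to J_\infty$.

Put $j=(J-J_0)/b$ and $\psi=(\phi-\phi_0)/b$. They are bounded at $\tau=T$, because $\sigma-1=o(b)$. While the solution stays in $\mathcal D$, equations \eqref{polar} and \eqref{Omega} give
\begin{equation}\label{jpsi}
\begin{aligned}
j'&=O(\tau^{-17/12})(|j|+|\psi|)+e_1/b,\\
\psi'&=\frac{\sigma-1}bF^{1/3}\big(\sqrt3+O(\tau^{-1})\big)
-F^{-2/3}e^{-\gamma\tau}\big(\tfrac7{12}+O(\tau^{-1})\big)j\\
&\qquad+O(\tau^{-17/12})(|j|+|\psi|)+e_2/b .
\end{aligned}
\end{equation}
The first term of $\psi'$ has integral $O((\eps\tau)^{4/3}/b)$, which is $o(\tau^{1/3})$ by \eqref{sizes}. Let
$$
m(\tau)=\sup_{T\le s\le\tau}\big(|j(s)|+s^{-1/3}|\psi(s)|\big).
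$$
Integrating the first equation and inserting the result in the second, we obtain
$$
m(\tau)\le C+C\int_T^\tau s^{-13/12}m(s)\,ds .
$$
The kernel is integrable, so Gronwall's inequality gives $m\le C$. It follows that
\begin{equation}\label{tail}
|j(\tau)-j(s)|\le Cs^{-1/12}+o(1),\qquad T\le s\le\tau\le\tau_1 .
\end{equation}

Now linearise \eqref{lim} along the solution starting at $Z_-$, with initial vector $\bu$. In the coordinates $(J,\phi)$, the resulting variation $(\hat j,\hat\psi)$ solves a linear system of the form
\begin{equation}\label{lin}
\hat j'=O(\tau^{-17/12})\hat j+O(\tau^{-17/12})\hat\psi,\qquad
\hat\psi'=O(\tau^{-2/3})\hat j+O(\tau^{-17/12})\hat\psi .
\end{equation}
The same argument shows that $\hat j(\tau)=j_\infty(\bu)+O(\tau^{-1/12})$. Here $j_\infty$ is a real linear form that depends only on the limit equation, and in particular not on $N_0$ or $T$.

\begin{lemma}\label{l:nonzero}
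The linear form $j_\infty$ is not zero.
\end{lemma}

\begin{proof}
Otherwise every solution of \eqref{lin} has $\hat j=O(\tau^{-1/12})$. Integrate the second equation from $T$ and the first from $\infty$, alternately. This yields in turn
$$
\hat\psi=O(\tau^{1/4}),\qquad \hat j=O(\tau^{-1/6}),\qquad \hat\psi=O(\tau^{1/6}),\qquad \hat j=O(\tau^{-1/4}).
$$
The Wronskian of two independent solutions then tends to $0$. This contradicts Liouville's formula, because the trace of \eqref{lin} is integrable.
\end{proof}

On bounded intervals $j$ converges to $\hat j$. Together with \eqref{tail}, this gives
$$
|j(\tau)-j_\infty(\bu)|\le C\tau^{-1/12}+o(1),
$$
uniformly in $\tau$. Laplace's method gives
\begin{equation}\label{laplace}
b\int_0^{\tau_1}F^{-2/3}e^{-\gamma s}ds=b\,\eps^{-1/3}\int_0^{3\pi/4}\frac{e^{-kt}\,dt}{(\sin t)^{2/3}}=\Gamma(\tfrac13)\,\chi+o(1).
\end{equation}
With an extra factor $s^{-1/12}$ in the integrand, this expression is $O(b\gamma^{-1/4})=o(1)$. We multiply the second equation of \eqref{jpsi} by $b$ and integrate, to find
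\begin{equation}\label{phase}
\phi(\tau)-\phi_0(\tau)=\sqrt3(\sigma-1)\int_0^\tau F^{1/3}ds-\tfrac7{12}\,j_\infty(\bu)\,b\int_0^\tau F^{-2/3}e^{-\gamma s}ds+o(1).
\end{equation}
By the definition of $\sigma$,
\begin{equation}\label{a}
\sqrt3(\sigma-1)\int_0^\ell F^{1/3}ds=-a .
\end{equation}
Hence $|\phi-\phi_0|\le|a|+\Gamma(\frac13)\chi|j_\infty(\bu)|+o(1)$. The leading terms do not depend on $N_0$, and we choose $N_0$ to exceed their supremum by $1$. Since also $J-J_0=O(b)$, the solution cannot reach the boundary of $\mathcal D$ when $k$ is large. All these estimates therefore hold up to $\tau_1$.

\subsection{The return}
On $[\tau_1,\ell-T]$ we use the variable
$$
w(\tau)=v(\tau)\exp\Big(-i\sqrt3\,\sigma\int_\tau^\ell F^{1/3}ds\Big).
$$
By \eqref{a}, the exponential factor and its inverse are bounded, also for complex $a$. Formulas \eqref{laplace}--\eqref{a} give
\begin{equation}\label{w1}
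w(\tau_1)=\sqrt{J_\infty}\,\exp\Big(i\big(\Theta_0+a+\tfrac7{12}\Gamma(\tfrac13)\chi\,j_\infty(\bu)\big)\Big)+o(1),
\end{equation}
where $\Theta_0=-\phi_0(\tau_1)-\sqrt3\int_{\tau_1}^\ell F^{1/3}$ is real and independent of $(\bu,a)$.

As long as $w$ stays bounded, \eqref{v} implies
$$
\|w'\|\le C\big(F^{-2/3}e^{-\gamma\tau}+F^{-17/12}\big)\|w\|+C\|Q_1\| .
$$
We have $\int_{\tau_1}^\ell F^{-2/3}e^{-\gamma\tau}d\tau=O(\eps^{-1/3}b^{3/2})=o(1)$. So for every large fixed $S$, the solution exists up to $\ell-S$, and
\begin{equation}\label{w2}
\|w(\ell-S)-w(\tau_1)\|\le CS^{-5/12}+o(1),
\end{equation}
with $C$ independent of $S$.

Put $s=\ell-\tau$. For bounded $s\geq T$, the coordinate $\xi$ and the exponential factor in $w$ converge as $k\to\infty$, and $A/b\to s^{-1/2}$. Hence $Z-Z_*=O(b)$ for $0\le s\le S$. Up to $o(1)$, the quotient $(Z-Z_*)/b$ solves on this interval the variational equation along the limiting solution $(X_+,-V_+)(s)$. It follows that
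$$
\cG_a(Z_c+b\bu)=Z_c+b\big(\Lambda_S\,w(\ell-S)+o(1)\big),
$$
where $\Lambda_S:\CC\to\RR^2$ is a real-linear isomorphism determined by the limit equation. For complex data it acts on the pair $(w,\bar w)$.

In the variable $w$, this variational equation has coefficients $O(s^{-17/12})$, by \eqref{Q}. They are integrable, so $\Lambda_S$ converges to an isomorphism $\Lambda$ as $S\to\infty$. Using \eqref{w2}, and letting first $k$ and then $S$ tend to infinity, we obtain
\begin{equation}\label{return}
\cG_a(Z_c+b\bu)=Z_c+b\big(\Lambda\,w(\tau_1)+o(1)\big).
\end{equation}

\subsection{End of the proof}
By Lemma \ref{l:nonzero}, $j_\infty\circ\Lambda$ is a nonzero real-linear form on $\CC$. So there are $\theta_0\in\RR$ and $c_*>0$ with
\begin{equation}\label{cstar}
\tfrac7{12}\Gamma(\tfrac13)\sqrt{J_\infty}\;j_\infty\big(\Lambda(e^{i\theta_0}z)\big)=c_*\re z\qquad\text{for all }z\in\CC .
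\end{equation}
Define the coordinate $z$ by $Z=Z_c+b\sqrt{J_\infty}\,\Lambda(e^{i\theta_0}z)$, and put $\Theta=\Theta_0-\theta_0$. Then \eqref{w1} and \eqref{return} read
$$
\cG_a(z)=\exp\Big(i\big(\Theta+a+K\tfrac{z+\bar z}2\big)\Big)+o(1).
$$
The error is holomorphic in $(z,\bar z,a)$ and tends to zero uniformly on bounded subsets of $\CC^3$. Cauchy's estimates give assertion (1).

For (2), consider real solutions that start in the compact set of Lemma \ref{l:abs}. Their action is bounded on $[0,\ell]$, so $|\xi|\le CF^{-1/2}$ and Lemma \ref{l:diff} applies for suitable $N$ and $T$. By \eqref{v} and \eqref{Q}, $|v|$ stays bounded. Thus $Z-Z_*=O(b)$ at $\ell-T$, and therefore at $\ell$. In other words, $\cG_a$ sends this compact set into a disc $|z|\le R$, with $R$ independent of $k$. By (1), that disc and $\cM$ are sent into an $o(1)$-neighbourhood of the unit circle. \qed

\section{Proof of Theorem \ref{thB}}\label{s:B}

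\subsection{Reduction to a singular limit}
Let $K_0=2\pi n$. If the theorem were false, there would be a sequence $(k_m,B^{(m)})$, with $k_m\to\infty$ and $K(k_m,B^{(m)})\to K_0$, whose windows contain no set with the stated properties. This sequence satisfies \textbf{(P2)}.

Let $\Theta_m$ be the phase in Theorem \ref{thA}, and choose $a_m\in[-\pi,\pi]$ with $\Theta_m+a_m\equiv\frac\pi2\pmod{2\pi}$. For $|a|\le\pi$, let $\cF_{a,m}$ be the restriction of $\cG_{a_m+a}$ to $\cM$, written in the coordinates $z=(1+y)e^{i\theta}$. By Theorem \ref{thA},
\begin{equation}\label{singular}
\cF_{a,m}(\theta,y)\longrightarrow\Big(\frac\pi2+a+K_0(1+y)\cos\theta,\ 0\Big)
\end{equation}
in $C^3$ with respect to $(\theta,y,a)$. So $h_a(\theta)=\frac\pi2+a+K_0\cos\theta$. We take $a^\star=0$ and write $h=h_0$.

\subsection{Verification of the hypotheses}
The critical set is $\mathcal C=\{0,\pi\}$. Since $K_0\in2\pi\mathbb Z$, both critical points are mapped to $\frac\pi2$, a fixed point with multiplier $-K_0$.

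\begin{description}
\item[(H1)] The maps are restrictions of analytic diffeomorphisms. Their Jacobian in the coordinate $z$ is constant, by \eqref{det}. Polar coordinates on $\cM$ change it by a factor between $\frac13$ and $3$.

\item[(H2) and (H3)] This is \eqref{singular}.

\item[(H4)] Take $\delta_0=\arcsin(11/K_0)$, $\lambda_0=\log11$ and $c_0=m_0=1$. Outside $\mathcal C_{\delta_0}$ we have $|h'|\ge11$, which gives (M1). Condition (M2) is clear.

For (M3), let $\theta$ be at distance $d\in(0,\delta_0)$ from $\mathcal C$. Define $\eta_1=K_0(1-\cos d)$ and $\eta_{j+1}=K_0\sin \eta_j$, and let $p$ be the first index with $\eta_p\ge1$. For $0<j<p$ we have $h^j(\theta)=\frac\pi2\pm \eta_j$. This point lies outside $\mathcal C_{\delta_0}$, and there $|h'|=K_0\cos \eta_j\ge K_0/2$. Moreover $1\le \eta_p\le K_0^pd^2$. Therefore
$$
|(h^p)'(\theta)|\ge\frac{K_0d}2\Big(\frac{K_0}2\Big)^{p-1}\ge\Big(\frac{\sqrt{K_0}}2\Big)^p\ge11^p .
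$$

\item[(H5)] The critical values move with speed $1$. The continuation of the fixed point solves $q=\frac\pi2+a+K_0\cos q$, so $q'(0)=1/(1+K_0)\ne1$.

\item[(H6)] At the critical points, the derivative with respect to $y$ is $\pm K_0$.

\item[(H7)] We have $\lambda_0>\log10$. Each of the intervals $[0,\pi]$ and $[\pi,2\pi]$ is wrapped $2n$ times around the circle.
\end{description}

\subsection{From the half-period map to the period map}
For large $m$, Theorem \ref{WY} provides a positive measure set of values of $a$, and hence of amplitudes in $W(B^{(m)})$. Fix one of them, and let $\nu$ be the SRB measure of $\cG$. Every orbit enters $\cM$, and $\cG$ is a diffeomorphism. So almost every point of the plane has a positive Lyapunov exponent and is $\cG$-generic for $\nu$. Positivity of the exponent, the SRB property, mixing and exponential decay all pass to $\cP=\cG^2$. In particular, $\nu$ is ergodic for $\cP$.

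Let $\nu'$ be either an ergodic SRB measure of $\cP$, or a limit of the $\cP$-empirical measures of a $\cG$-generic point. In both cases $\frac12(\nu'+\cG_*\nu')=\nu$; in the first case this follows from the uniqueness in Theorem \ref{WY}. Thus $\nu'$ is $\cP$-invariant and $\nu'\le2\nu$, and ergodicity forces $\nu'=\nu$.

Assertions (1)--(3) therefore hold on a positive measure subset of $W(B^{(m)})$. This contradicts the choice of the sequence. \qed

\section{Proof of Theorem \ref{thC}}\label{s:C}

The derivative of $z\mapsto\exp(i(\Theta+a+K\re z))$ has norm $K$ at every point. If $K<1$, Theorem \ref{thA} shows that for large $k$ the map $\cG_a$ is a contraction of the disc $|z|\le\frac32$, which absorbs all bounded sets. This proves (1).

Let $K>1$. If $\Theta+a\equiv\frac\pi2$, the limit map fixes $z=i$, with eigenvalues $-K$ and $0$. If $\Theta+a\equiv-K$, it fixes $z=1$, with both eigenvalues zero. Both congruences have solutions with $|a|\le\pi$. These fixed points are hyperbolic, uniformly for $K\in\mathcal K$. They therefore persist for $\cG_a$, for large $k$ and on intervals of $a$, as a saddle and a sink. This proves (2). \qed

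\section{The mechanism: a geometrical interpretation}\label{s:mech}

\subsection{Excitation, twist and contraction}
Each half-period has three stages. When the force changes sign, the solution cannot follow the bottom of the well and begins to oscillate, with action close to $J_\infty$. This is the content of Lemma \ref{l:pos}. The frequency of the oscillation depends on its action, by \eqref{Omega}, so a difference of actions becomes a difference of phases about $\gamma^{-1/3}$ times larger. Friction then multiplies the amplitude by $b$.

The phase of the small remaining oscillation changes the action created at the next zero of the force by an amount of order $b$. This is the content of Lemma \ref{l:nonzero}. One phase thus influences the next with a gain of order $b\gamma^{-1/3}$, which is the twisting number. The disc $|z|\le\frac32$ is stretched into a thin strip that winds around the unit circle, and for large $K$ it winds many times.

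\subsection{Concluding remarks}
The limit in Theorem \ref{thA} is periodic in $a$, that is, in $B^{1/3}$. In our regime this gives a rigorous form to the recurrence of bifurcation patterns observed in \cite{PL}. It corresponds to the periodicity in the logarithm of the unfolding parameter in \cite{Ro}.

The results are asymptotic. We do not estimate $k_0$, and we make no claim about the particular small values of $k$ used in Ueda's simulations. For fixed small damping the half-period map is not close to a map of rank one, and our method does not decide whether almost every solution can be chaotic there.

\begin{thebibliography}{99}

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer (2006).

\bibitem{BC} M. Benedicks, L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991) 73--169.

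\bibitem{BY} M. Benedicks, L.-S. Young, \emph{Sinai--Bowen--Ruelle measures for certain H\'enon maps}, Invent. Math. 112 (1993) 541--576.

\bibitem{BS} J.G. Byatt-Smith, \emph{Regular and chaotic solutions of Duffing's equation for large forcing}, IMA J. Appl. Math. 37 (1986) 113--145.

\bibitem{Ca} T. Caby, \emph{Existence of SRB measures for some R\"ossler systems}, arXiv:2611.23279 (2026).

\bibitem{Du} G. Duffing, \emph{Erzwungene Schwingungen bei ver\"anderlicher Eigenfrequenz und ihre technische Bedeutung}, Vieweg (1918).

\bibitem{ES} G. Eilenberger, K. Schmidt, \emph{Poincar\'e maps of Duffing-type oscillators and their reduction to circle maps. I. Analytic results}, J. Phys. A 25 (1992) 6335--6356.

\bibitem{GH} J. Guckenheimer, P. Holmes, \emph{Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields}, Springer (1983).

\bibitem{Ho} P. Holmes, \emph{A nonlinear oscillator with a strange attractor}, Phil. Trans. Roy. Soc. London A 292 (1979) 419--448.

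\bibitem{LL} L.D. Landau, E.M. Lifshitz, \emph{Mechanics}, 3rd ed., Pergamon (1976).

\bibitem{Lo} W.S. Loud, \emph{Boundedness and convergence of solutions of $x''+cx'+g(x)=e(t)$}, Duke Math. J. 24 (1957) 63--72.

\bibitem{MV} L. Mora, M. Viana, \emph{Abundance of strange attractors}, Acta Math. 171 (1993) 1--71.

\bibitem{OS} W. Ott, M. Stenlund, \emph{From limit cycles to strange attractors}, Commun. Math. Phys. 296 (2010) 215--249.

\bibitem{PL} U. Parlitz, W. Lauterborn, \emph{Superstructure in the bifurcation set of the Duffing equation}, Phys. Lett. A 107 (1985) 351--355.

\bibitem{Ro} A.A.P. Rodrigues, \emph{``Large'' strange attractors in the unfolding of a heteroclinic attractor}, arXiv:2111.02556 (2021).

\bibitem{Ru} D. Ruelle, \emph{Strange attractors}, Math. Intelligencer 2 (1980) 126--137.

\bibitem{SM} C.L. Siegel, J.K. Moser, \emph{Lectures on Celestial Mechanics}, Springer (1971).

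\bibitem{Ue} Y. Ueda, \emph{Randomly transitional phenomena in the system governed by Duffing's equation}, J. Stat. Phys. 20 (1979) 181--196.

\bibitem{WOk} Q. Wang, A. Oksasoglu, \emph{Dynamics of homoclinic tangles in periodically perturbed second-order equations}, J. Diff. Eqs. 250 (2011) 710--751.

\bibitem{WO} Q. Wang, W. Ott, \emph{Dissipative homoclinic loops of two-dimensional maps and strange attractors with one direction of instability}, Comm. Pure Appl. Math. 64 (2011) 1439--1496; see also arXiv:0802.4283, \S3.2.

\bibitem{WY01} Q. Wang, L.-S. Young, \emph{Strange attractors with one direction of instability}, Commun. Math. Phys. 218 (2001) 1--97.

\bibitem{WY02} Q. Wang, L.-S. Young, \emph{From invariant curves to strange attractors}, Commun. Math. Phys. 225 (2002) 275--304.

\bibitem{WY08} Q. Wang, L.-S. Young, \emph{Toward a theory of rank one attractors}, Ann. of Math. 167 (2008) 349--480.

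\bibitem{WY13} Q. Wang, L.-S. Young, \emph{Dynamical profile of a class of rank-one attractors}, Ergodic Theory Dynam. Systems 33 (2013) 1221--1264.

\end{thebibliography}
\end{document}
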